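\documentclass[12pt,oneside]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{Lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defins}{Definitions}
\newtheorem*{defin}{Definition}

\title[Invariant subspaces in Krein spaces]{Invariant Subspaces in Krein Spaces:\\ the Compactness Condition is Sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a bounded self-adjoint operator in a Krein space which has no
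maximal nonnegative invariant subspace, and in fact no nontrivial invariant
subspace at all. Its corner $P_+AP_-$ can be any prescribed non-compact
operator. Hence compactness in the Pontryagin--Krein--Langer--Azizov theorem
cannot be replaced by a weaker condition on the corner. In the positive
direction, we show that Shkalikov's version of this theorem for unbounded
dissipative operators needs no condition on the first column of the operator
matrix and no splitting of the domain.
\end{abstract}

\maketitle

Throughout, $H=H_+\oplus H_-$ is a separable complex Hilbert space, $P_\pm$ are
the orthogonal projections onto $H_\pm$, and $J=P_+-P_-$. We write
$\KK=\{H,J\}$ for the Krein space with the form $[x,y]=(Jx,y)$, and $\CC^\pm$
for the open upper and lower half-planes. Subspaces are closed.

\begin{defins}
1. A subspace on which $[x,x]\ge0$ is called \emph{nonnegative}. The maximal
ones are exactly the graphs $\{u\oplus Ku:u\in H_+\}$ of contractions
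$K:H_+\to H_-$; see \cite{AI}.

2. An operator $A$ is \emph{dissipative} in $\KK$ if $\Im[Ax,x]\ge0$ on
$\D(A)$, and \emph{$m$-dissipative} if moreover $JA+i$ is onto. The case $J=1$
gives the Hilbert space notions. A bounded $A$ is \emph{self-adjoint} in $\KK$
if it equals $A^\#:=JA^*J$, and \emph{unitary} in $\KK$ if $A^\#=A^{-1}$.

3. As in \cite{Sh1}, a subspace $\LL$ is called \emph{$A$-invariant} if
$\D(A)\cap\LL$ is a dense part of $\LL$ which $A$ maps into $\LL$. A bounded
operator is \emph{transitive} if its only invariant subspaces are $\{0\}$
and~$H$.
\end{defins}

Put $\D_\pm=\D(A)\cap H_\pm$. The restriction of $A$ to $\D_+\oplus\D_-$ is a
matrix $(A_{kl})$ whose second column is
\[
 A_{12}=P_+A|_{\D_-},\qquad A_{22}=P_-A|_{\D_-}.
\]
We call $A_{12}$ the \emph{corner} of $A$. The properties under study are:
\begin{itemize}
\item[(a)] $A$ has a maximal nonnegative invariant subspace $\LL^+$;
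\item[(b)] $\LL^+$ can be chosen so that $A^+=A|_{\LL^+}$ satisfies
$\CC^-\subset\rho(A^+)$.
\end{itemize}

\medskip
{\large\textbf{Background}}

\medskip
The history of the first three results, with references to the original papers,
can be found in \cite{AI,KST,Sh2}.

\begin{thm}[Pontryagin, 1944]
If $\dim H_+<\infty$, every self-adjoint operator in $\KK$ has properties
{\rm(a)} and {\rm(b)}.
\end{thm}

\begin{thm}[Langer, Krein, Azizov, 1961--1985]
The same is true in any Krein space for an $m$-dissipative $A$ such that
$\D(A)\supset H_+$ and $A_{12}$ is $A_{22}$-compact.
\end{thm}

\begin{thm}[Shkalikov, 2005; \cite{Sh1,Sh2}]
Suppose that, for some $\mu\in\CC^+$,
\begin{itemize}
\item[(i)] $A$ is densely defined and dissipative in $\KK$;
\item[(ii)] $-A_{22}$ is $m$-dissipative in the Hilbert space $H_-$;
\item[(iii)] $\D(A)=\D_+\oplus\D_-$, and $(A_{22}-\mu)^{-1}A_{21}$ is bounded;
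\item[(iv)] $G(\mu)=A_{12}(A_{22}-\mu)^{-1}$ is compact.
\end{itemize}
Then the closure $\overline A$ has property {\rm(a)}. It has property
{\rm(b)} exactly when it is $m$-dissipative in $\KK$.
\end{thm}

Later work includes Pyatkov's criteria in terms of interpolation spaces
\cite{Py} and the theorems of Langer and Tretter on self-adjoint matrices with
four unbounded entries \cite{LT}; see also \cite{AG}. Behind these results
stands the question whether compactness is needed at all: \emph{does every
bounded dissipative, or at least every bounded self-adjoint, operator in $\KK$
have property} (a)? The self-adjoint case is the simplest instance of Phillips'
problem on invariant dual pairs for commutative algebras \cite{Ph}. To our
knowledge the question has remained open. Its Hilbert space relative was
settled recently.

\begin{thm}[Claude, 2026; \cite{C}, see the accounts in \cite{T,BO}]
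There is a transitive operator on the separable infinite-dimensional Hilbert
space.
\end{thm}

It can be taken quasinilpotent \cite{B}. This does not by itself decide the
question above. The usual way to make an operator $T$ self-adjoint in a Krein
space is to form $T\oplus T^*$, and this operator always has property~(a).

\medskip
\textbf{Our results} say that (iii) can be deleted and that (iv) cannot.

\begin{Thm}\label{A}
Under conditions {\rm(i)}, {\rm(ii)} and {\rm(iv)} there is a maximal
nonnegative $A$-invariant subspace $\LL^+$ such that
\begin{equation}\label{dom}
 \D(A)=(\D(A)\cap\LL^+)\dotplus\D_-.
\end{equation}
\end{Thm}

\begin{Thm}\label{B}
Under the same conditions, $A$ has property {\rm(b)} if and only if it is
$m$-dissipative in $\KK$.
\end{Thm}

These conditions pass from $A$ to $\overline A$ (Lemma~\ref{Lnorm}), so
Shkalikov's theorem is included. For an example with (i), (ii), (iv) but
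without (iii), take $H_+=H_-$, an unbounded $Q=Q^*$, a compact $C$, and
\[
 A=\begin{pmatrix} iQ^2&C\\ Q-C^*&-i\end{pmatrix},\qquad
 \D(A)=\D(Q^2)\oplus H_-.
\]

The next two theorems are the main results.

\begin{Thm}\label{C}
If $\dim H_+=\dim H_-=\infty$, there is a bounded self-adjoint operator $T$ in
$\KK$ which is quasinilpotent and transitive. In particular, $T$ does not have
property {\rm(a)}.
\end{Thm}

Thus Phillips' problem has a negative answer already for the algebra of
polynomials in one self-adjoint operator. The operator $e^{iT}$ is unitary in
$\KK$ and is transitive too, because its spectrum is $\{1\}$ and so $T$ is a
norm limit of polynomials in it. Hence Krein's theorem on unitary operators
with compact corner (see \cite{KST}) also fails without compactness.

\begin{Thm}\label{D}
Let $B:H_-\to H_+$ be any bounded non-compact operator. There are bounded
operators $A_{11}=A_{11}^*$ and $A_{22}=A_{22}^*$ such that
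\[
 A=\begin{pmatrix}A_{11}&B\\-B^*&A_{22}\end{pmatrix},
\]
which is self-adjoint in $\KK$, is quasinilpotent and transitive.
\end{Thm}

Bounded self-adjoint operators satisfy (i) and (ii). So Theorems \ref{A} and
\ref{D} together describe all bounded corners which guarantee~(a).

\begin{cor}
For a bounded $B:H_-\to H_+$ the following are equivalent:
\begin{enumerate}
\item $B$ is compact;
\item every $A$ with {\rm(i)}, {\rm(ii)} and $A_{12}\subset B$ has property
{\rm(a)};
\item every bounded self-adjoint $A$ in $\KK$ with $A_{12}=B$ has property
{\rm(a)}.
\end{enumerate}
\end{cor}

The proof of Theorems \ref{A} and \ref{B} is Krein's fixed point method,
applied to the Cayley transform of $JA$. This is a form of the
Potapov--Ginzburg transform \cite{AI}. Lemma~\ref{Lnorm}(2) and the use of
holomorphic Fredholm functions come from \cite{Sh1}.

The proof of Theorem~\ref{C} follows the scheme of \cite{C}, as described in
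\cite{T,BO}. From there we take the growing nilpotent Jordan blocks, the
diagonal embedding of each space into two copies of itself, the polynomials
acting almost independently on these copies, and the final counting argument.
The new part is an inductive step which respects an indefinite metric
(Lemma~\ref{Lstep}). In it the two copies are neutral subspaces in duality, and
they are separated by the approximate eigenvalues $\pm i$. Approximate
eigenvectors of Jordan blocks are also combined with a flip form, a bilinear
one, in \cite{X}. We give the whole argument and assume no result of these
papers. Theorem~\ref{D} is then obtained by a transversality argument.

\medskip
{\large\textbf{Proof of Theorems \ref{A} and \ref{B}}}

\medskip
In this part (i), (ii) and (iv) are assumed. Recall that a densely defined
dissipative operator has a dissipative closure and an $m$-dissipative
extension.

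\begin{Lem}\label{Lnorm}
{\rm(1)} Every dissipative extension of $A$ has the same $\D_-$, $A_{12}$ and
$A_{22}$ as $A$. {\rm(2)} $G(i\tau)$ is compact for $\tau>0$, and
$\|G(i\tau)\|\to0$ as $\tau\to+\infty$.
\end{Lem}

\begin{proof}
(1) For a dissipative extension $\widetilde A$, the operator
$\widetilde A_{22}-i$ is injective and extends the surjection $A_{22}-i$. So
their domains coincide.

(2) We have $G(i\tau)=G(\mu)R_\tau$ with
$R_\tau=(A_{22}-\mu)(A_{22}-i\tau)^{-1}$. Since
$\|(A_{22}-i\tau)^{-1}\|\le1/\tau$, the operators $R_\tau^*$ are uniformly
bounded for $\tau\ge1$ and tend to zero on the dense set $\D(A_{22}^*)$. Hence
they tend to zero strongly, and $\|R_\tau^*G(\mu)^*\|\to0$ by compactness.
\end{proof}

Replacing $A$ by $A/\tau$, we assume from now on that $G:=G(i)$ has norm less
than $1/3$. Fix an $m$-dissipative extension $\widetilde A$ of $A$, and put
\[
 M=(\widetilde A-iJ)(\widetilde A+iJ)^{-1}
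  =J(J\widetilde A-i)(J\widetilde A+i)^{-1}J.
\]
This is a contraction on $H$. For $w\in\D_-$ and $h=(A_{22}-i)w$ we have
\begin{equation}\label{col}
 (A+iJ)w=Gh\oplus h,\qquad P_+(A-iJ)w=Gh.
\end{equation}
As $h$ runs over $H_-$, this gives $M_{12}=(1-M_{11})G$. So $M_{12}$ is compact
and $\|M_{12}\|<2/3$.

For a contraction $K:H_+\to H_-$ define
\[
 W_K=(1-M_{12}K)^{-1}M_{11},\qquad \Phi(K)=M_{21}+M_{22}KW_K.
\]
Then $\|W_K\|\le3$ and
\begin{equation}\label{MK}
 M(u\oplus KW_Ku)=W_Ku\oplus\Phi(K)u,\qquad u\in H_+.
\end{equation}
Since $\|KW_KG\|<1$,
\begin{equation}\label{inv}
 \begin{pmatrix}1&G\\KW_K&1\end{pmatrix}\quad\text{is invertible in }H.
\end{equation}

\begin{Lem}\label{Lfix}
There is a contraction $K$ such that $\Phi(K)=K$ and $1-\zeta W_K$ is
invertible for all $|\zeta|<1$.
\end{Lem}

\begin{proof}
From \eqref{MK} and $\|M\|\le1$ we get
\begin{equation}\label{ineq}
 0\le\|W_Ku\|^2-\|KW_Ku\|^2\le\|u\|^2-\|\Phi(K)u\|^2 .
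\end{equation}
So $\Phi$ maps the set of contractions into itself. This set is convex, and it
is compact and metrizable in the weak operator topology.

The map $\Phi$ is continuous in that topology. Indeed, let $K_n\to K$ weakly,
and let $K_nW_{K_n}\to X$ weakly along a subsequence. Since $M_{12}$ is
compact, $W_{K_n}=M_{11}+M_{12}K_nW_{K_n}$ tends strongly to
$W=M_{11}+M_{12}X$ along this subsequence. Hence $X=KW$, and then $W=W_K$. Thus
$KW_K$ is the only cluster point of $K_nW_{K_n}$.

Take $0<r_n<1$ with $r_n\to1$. The Schauder--Tikhonov theorem gives
$K_n=r_n\Phi(K_n)$. We may assume that $K_n\to K$ weakly, and then $K=\Phi(K)$.
By \eqref{ineq}, $W_{K_n}$ is a contraction for the equivalent norm
$(\|u\|^2-\|K_nu\|^2)^{1/2}$. So $1-\zeta W_{K_n}$ is invertible for
$|\zeta|<1$.

Use the polar decomposition to write $M_{12}=Q_1Q_2$ with compact $Q_1,Q_2$.
The identity
\[
 (1-M_{12}K)(1-\zeta W_K)=1-\zeta M_{11}-Q_1Q_2K
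\]
shows that, for $|\zeta|<1$, the operator $1-\zeta W_K$ is invertible if and
only if
\[
 Z_K(\zeta)=1-Q_2K(1-\zeta M_{11})^{-1}Q_1
\]
is. The same holds for $K_n$. Here $K$ stands between two compact factors, so
$Z_{K_n}\to Z_K$ in norm, locally uniformly in the unit disc. The operator
$Z_K(0)$ is invertible. By the analytic Fredholm theorem, any $\zeta_0$ in the
disc is the centre of a small circle on which $Z_K$ is invertible. For large
$n$ the holomorphic functions $Z_{K_n}^{-1}$ are uniformly bounded on this
circle, hence also at $\zeta_0$. Therefore $Z_K(\zeta_0)$ is invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\LL^+$ be the graph of the operator $K$ of Lemma~\ref{Lfix}, and let
$W=W_K$. For $u\in H_+$ put $x(u)=(\widetilde A+iJ)^{-1}(u\oplus KWu)$. By
\eqref{MK}, $(\widetilde A-iJ)x(u)=Wu\oplus Ku$. Regrouping the components, we
obtain
\begin{equation}\label{pm}
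 (\widetilde A+i)x(u)=u\oplus Ku,\qquad (\widetilde A-i)x(u)=Wu\oplus KWu.
\end{equation}
Hence $x(u)$ and $\widetilde Ax(u)$ lie in $\LL^+$. By \eqref{col} and
\eqref{inv}, $\D(\widetilde A)=x(H_+)\dotplus\D_-$. Since
$\LL^+\cap H_-=\{0\}$, it follows that $\D(\widetilde A)\cap\LL^+=x(H_+)$. In
particular $A$ maps $\D(A)\cap\LL^+$ into $\LL^+$.

Since $\D_-\subset\D(A)\subset\D(\widetilde A)$, the decomposition of
$\D(\widetilde A)$ implies \eqref{dom}. Consequently
$P_+(\D(A)\cap\LL^+)=P_+\D(A)$ is dense in $H_+$, so $\D(A)\cap\LL^+$ is dense
in~$\LL^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $A=\widetilde A$ and $\lambda\in\CC^-$. By \eqref{pm},
\[
 P_+(A-\lambda)x(u)=\frac{i-\lambda}{2i}\,(1-\zeta W)u,\qquad
 \zeta=\frac{\lambda+i}{\lambda-i},\quad|\zeta|<1 .
\]
The map $u\mapsto x(u)$ is bounded, and $P_+:\LL^+\to H_+$ is an isomorphism.
So Lemma~\ref{Lfix} gives $\lambda\in\rho(A^+)$.

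Conversely, let (b) hold for the graph of some contraction $K$. For $u\in H_+$
put $x=(A^++i)^{-1}(u\oplus Ku)$, and write $(A-i)x=v\oplus Kv$. Then
$(A+iJ)x=u\oplus Kv$ and $P_+(A-iJ)x=v$. Hence $v=M_{11}u+M_{12}Kv$, that is,
$v=W_Ku$. Now \eqref{col} and \eqref{inv} show that $A+iJ=J(JA+i)$ is onto.
\end{proof}

\medskip
{\large\textbf{Proof of Theorem \ref{C}}}

\medskip
From now on all operators are bounded, and ``self-adjoint'' refers to the
indefinite form. An orthogonal sum of Krein spaces carries the sum of their
symmetries. We write $N^{(k)}$ for the orthogonal sum of $k\le\infty$ copies of
$N$. We write $N\cong N'$ if $N$ and $N'$ are intertwined by a bounded
bijection which preserves the indefinite forms.

\begin{defin}
A \emph{cell} of size $d$ is a self-adjoint operator $t$ in a $d$-dimensional
Krein space $\{E,j\}$ such that $t^d=0\ne t^{d-1}$. We denote by
$\mathcal P(t)$ the set of polynomials $p$ with $\deg p<d$, $p(0)=0$ and
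$\|p(t)\|\le1$, and put $\mathcal B(t)=\{p(t):p\in\mathcal P(t)\}$.
\end{defin}

Both sets are compact. The invariant subspaces of a cell form the chain
$\ran t^k$, $0\le k\le d$. By the canonical form of self-adjoint matrices
\cite[Ch.~5]{GLR}, $E$ has a basis $u_0,\dots,u_{d-1}$ such that
\begin{equation}\label{can}
 tu_k=u_{k+1}\quad(u_d:=0),\qquad [u_k,u_l]=\pm\delta_{k+l,d-1}.
\end{equation}
The sign is that of the semidefinite form $[t^{d-1}x,x]$. Let $C_d^\pm$ be the
cell for which this basis is orthonormal. Thus $t\cong C_d^+$ or
$t\cong C_d^-$.

\begin{Lem}\label{Lstep}
Let $t$ be a cell of size $d\ge2$ in $\{E,j\}$, and let $0<\eps\le1$. There is
a cell $t'$ in a Krein space
\[
 E'=E\oplus E\oplus R,\qquad
 j'=\begin{pmatrix}0&j\\j&0\end{pmatrix}\oplus j_R,\qquad R\ne\{0\},
\]
with the following properties:
\begin{enumerate}
\item $\|t'-(t\oplus t\oplus0)\|\le\eps$;
\item for any $a,b\in\mathcal B(t)$ there is $c\in\mathcal B(t')$ with
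$\|c-(a\oplus b\oplus0)\|\le\eps$;
\item $t'$ has an invariant subspace $\Lambda$ which contains the second copy
of $E$ and is orthogonal, in the Hilbert sense, to the first.
\end{enumerate}
\end{Lem}

\begin{proof}
We use parameters $\rho>0$, $n\ge2$ and $\lambda>0$, to be chosen in this
order.

Let $V=\CC^{2n}$ with the standard basis $e_0,\dots,e_{2n-1}$. Consider the
shift $Ye_k=e_{k+1}$ (where $e_{2n}:=0$) and the flip $\phi e_k=e_{2n-1-k}$, so
that $\phi Y\phi=Y^*$. The vectors
\[
 v_1=n^{-1/2}\sum_{k=0}^{n-1}i^{-k}e_k,\qquad v_2=\phi v_1
\]
are orthonormal. Each of $(Y-i)v_1$, $(Y^*+i)v_1$, $(Y+i)v_2$, $(Y^*-i)v_2$ has
norm at most $\sqrt{2/n}$. Let $V_0=\{v_1,v_2\}^\perp$, and let $Y_0$ be the
compression of $Y$ to $V_0$. With respect to
$V=\CC v_1\oplus\CC v_2\oplus V_0$ we have
\begin{equation}\label{Y}
 \|Y-(i\oplus(-i)\oplus Y_0)\|=O(n^{-1/2}),\qquad\|Y_0\|\le1 .
\end{equation}
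Put $E'=E\otimes V$, $j'=j\otimes\phi$ and $R=E\otimes V_0$. The two copies of
$E$ are $E\otimes v_1$ and $E\otimes v_2$. Since $\phi$ interchanges $v_1$ and
$v_2$, the symmetry $j'$ has the stated form.

In the basis \eqref{can} let $\gamma=\pm[\,\cdot\,,u_0]u_0$. This self-adjoint
operator sends $u_{d-1}$ to $u_0$ and the other $u_k$ to zero. The operator
\[
 s=t\otimes1+\lambda\,\gamma\otimes Y
\]
is self-adjoint in $\{E',j'\}$. It sends $u_k\otimes v$ to $u_{k+1}\otimes v$
for $k<d-1$, and $u_{d-1}\otimes v$ to $\lambda u_0\otimes Yv$. So $s$ is a
cell of size $2nd$, and $s^d=\lambda(1\otimes Y)$.

The operator $Du_k=\rho^{\,k-(d-1)/2}u_k$ is unitary in $\{E,j\}$, and
$DtD^{-1}=\rho t$. Hence $U=1\oplus1\oplus(D\otimes1_{V_0})$ is unitary in
$\{E',j'\}$. The norms $\|U^{\pm1}\|$ do not depend on $n$ or $\lambda$. We
define the new cell by
\[
 t'=UsU^{-1}.
\]

To prove (3), let $V'=\Lin\{e_k:k\ge n\}$ and $\Lambda=E\otimes V'$. This
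subspace is $s$-invariant. Since $v_1\perp V'$ and $v_2\in V'$, it is situated
as required, and $V'=\CC v_2\oplus(V'\cap V_0)$. Therefore $U\Lambda=\Lambda$,
and $\Lambda$ is $t'$-invariant.

To prove (1) and (2), put
\[
 t_*=t\oplus t\oplus(\rho t\otimes1),\qquad
 y_*=i\oplus(-i)\oplus(1\otimes Y_0),\qquad y=\lambda^{-1}(t')^d .
\]
For fixed $\rho$ and $n$ we have $t'\to t_*$ as $\lambda\to0$. The operator
$y=U(1\otimes Y)U^{-1}$ does not depend on $\lambda$. Since $U$ commutes with
$y_*$, \eqref{Y} shows that $\|y-y_*\|\to0$ as $n\to\infty$ for fixed $\rho$.
For $p,q\in\mathcal P(t)$ write
\[
 F_{p,q}(X,Z)=\tfrac12\,p(X)(1-iZ)+\tfrac12\,q(X)(1+iZ).
\]
Then $F_{p,q}(t_*,y_*)=p(t)\oplus q(t)\oplus r$, where
$\|r\|\le\|p(\rho t)\|+\|q(\rho t)\|$.

Let $\eta=\eps/8$. Choose $\rho$ so that $\|\rho t\|\le\eta$ and
$\|p(\rho t)\|\le\eta$ for all $p\in\mathcal P(t)$. This is possible because
$\mathcal P(t)$ is compact and $p(0)=0$. Note that then $\|p(t_*)\|\le1$. Next
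choose $n$ so that $\|y-y_*\|\le\eta$. Finally choose $\lambda$ so that
$\|t'-t_*\|\le\eta$ and $\|F_{p,q}(t',y)-F_{p,q}(t_*,y)\|\le\eta$ for all
$p,q\in\mathcal P(t)$. Then (1) holds, and
\[
 \|F_{p,q}(t',y)-(p(t)\oplus q(t)\oplus0)\|\le4\eta .
\]
The operator $F_{p,q}(t',y)$ is a polynomial in $t'$ without constant term, and
its norm is at most $1+4\eta$. So $c=(1+4\eta)^{-1}F_{p,q}(t',y)$ satisfies (2)
for $a=p(t)$, $b=q(t)$.
\end{proof}

We embed $E$ into $E'$ by the isometry $\iota x=2^{-1/2}(x\oplus x\oplus0)$. It
satisfies
\begin{equation}\label{iota}
 j'\iota=\iota j,\qquad (a\oplus a\oplus0)\iota=\iota a
 \quad\text{for every operator $a$ on $E$}.
\end{equation}

\begin{Lem}\label{Lreach}
In the setting of Lemma~\ref{Lstep} there is $\delta>0$ with the following
property. If each of $f,g\in E'$ is at distance at most $1/2$ from the unit
sphere of $\iota E$, then $(cf,g)\ge\delta$ for some $c\in\mathcal B(t')$.
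\end{Lem}

\begin{proof}
By (3), a unit vector of $\iota E$ is at distance $2^{-1/2}$ from both
$\Lambda$ and $\Lambda^\perp$. So $f\notin\Lambda$ and $g\notin\Lambda^\perp$.
The invariant subspace $\ran(t')^k$ generated by $f$ therefore contains
$\Lambda$ strictly. Hence
$\{p(t')f:p(0)=0\}=\ran(t')^{k+1}$ contains $\Lambda$ and is not orthogonal to
$g$. Thus the continuous function $\max_{c\in\mathcal B(t')}|(cf,g)|$ is
positive on the compact set of admissible pairs $(f,g)$. Let $\delta$ be its
minimum, and multiply $c$ by a suitable unimodular number.
\end{proof}

Let $\mathcal T$ be the class of those operators in Krein spaces which are norm
limits of quasinilpotent transitive self-adjoint operators. It is closed under
norm limits and under $\cong$. All Krein spaces with $\dim H_\pm=\infty$ are
isomorphic, so the next lemma proves Theorem~\ref{C}.

\begin{Lem}\label{Llimit}
For every $d\ge2$ the operator
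$(C_d^+\oplus C_d^-\oplus C_1^+\oplus C_1^-)^{(\infty)}$ belongs to
$\mathcal T$.
\end{Lem}

\begin{proof}
\emph{The construction.} Start with $t_0=C_d^+$ and any $\eps_0\in(0,1]$. Given
a cell $t_k$ of size $d_k$ in $\{E_k,j_k\}$ and a number $\eps_k$,
Lemmas~\ref{Lstep} and~\ref{Lreach} produce a cell $t_{k+1}$ and a number
$\delta_{k+1}$. For $k\ge1$ we choose $\eps_k$ after $t_k$ and $\delta_k$ are
known. We require that
\[
 0<\eps_k\le\min\{\eps_{k-1}/2,\ \delta_k/8\},
\]
and that for any Hilbert space operators with $\|X_0\|\le\|t_k\|$ and
$\|X-X_0\|\le2\eps_k$,
\begin{equation}\label{cont}
 \|p(X)-p(X_0)\|\le1/k\qquad
 \text{for all }p\in\mathcal P(t_k)\cup\{(kz)^{d_k}\}.
\end{equation}
This is possible since these polynomials have bounded degrees and coefficients.

Regard $E_k$ as a subspace of $E_{k+1}$ by means of $\iota$, and let $H$ be the
completion of $\bigcup E_k$. By \eqref{iota} the $j_k$ define a symmetry $J$ on
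$H$. Likewise, an operator $a$ on $E_k$ extends to $a\oplus a\oplus0$ on
$E_{k+1}$ and, by iteration, to an operator $\hat a$ on $H$. The map
$a\mapsto\hat a$ is linear, multiplicative and isometric. By the form of $j'$,
it takes self-adjoint operators in $\{E_k,j_k\}$ to self-adjoint operators in
$\{H,J\}$. By Lemma~\ref{Lstep}(1), $\|\hat t_{k+1}-\hat t_k\|\le\eps_k$. So
there is a self-adjoint limit
\[
 T=\lim\hat t_k,\qquad\|T-\hat t_k\|\le2\eps_k .
\]
From \eqref{cont} we get $\|(kT)^{d_k}\|\le1$ for all $k\ge1$. Hence $T$ is
quasinilpotent.

For $m>k$, iterating the decomposition in Lemma~\ref{Lstep} gives
\begin{equation}\label{copies}
 E_m=\Bigl(\bigoplus_{\omega\in\{1,2\}^{m-k}}E_k\Bigr)\oplus R_{k,m}.
\end{equation}
Both summands reduce $j_m$ and are respected by the embedding into $E_{m+1}$.
Take $k=0$. On the first summand $\hat t_0=t_0\otimes1$ and
$J=j_0\otimes\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)^{\otimes m}$.
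On $R_{0,m}$ we have $\hat t_0=0$. The space $R_{0,m+1}$ contains two copies of
$R_{0,m}\neq\{0\}$ which are interchanged by $J$. Passing to the limit, we find
\[
 H=(E_0\otimes H_1)\oplus H_2,\quad J=(j_0\otimes J_1)\oplus J_2,\quad
 \hat t_0=(t_0\otimes1)\oplus0,
\]
where each of the symmetries $J_1,J_2$ has two infinite-dimensional
eigenspaces. Thus a Hilbert space unitary which intertwines the symmetries
identifies $\hat t_0$ with the operator in the statement. Since
$\|T-\hat t_0\|\le2\eps_0$ and $\eps_0$ is arbitrary, it remains to show that
$T$ is transitive.

\emph{Independence of the copies.} For any family $a_\omega\in\mathcal B(t_k)$
indexed as in \eqref{copies}, there is $c\in\mathcal B(t_m)$ with
\begin{equation}\label{indep}
 \Bigl\|c-\Bigl(\bigoplus_\omega a_\omega\Bigr)\oplus0\Bigr\|
 \le\eps_k+\dots+\eps_{m-1}\le2\eps_k .
\end{equation}
For $m=k+1$ this is Lemma~\ref{Lstep}(2). For larger $m$, apply the induction
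hypothesis in each of the two copies of $E_{m-1}$. This gives
$c_1,c_2\in\mathcal B(t_{m-1})$, and the error of $c_1\oplus c_2\oplus0$ is the
larger of the two errors. Then apply Lemma~\ref{Lstep}(2) to $c_1,c_2$.

\emph{Transitivity.} If $T$ is not transitive, there are unit vectors $f,g$
with $(p(T)f,g)=0$ for all polynomials $p$. Fix $k\ge1$ and unit vectors
$x,y\in E_{k-1}\subset E_k$ with $\|f-x\|\le1/4$ and $\|g-y\|\le1/4$.

For $m>k$ let $f^m,g^m$ be the orthogonal projections of $f,g$ onto $E_m$. Let
$f_\omega,g_\omega\in E_k$ be their components in \eqref{copies}, multiplied by
$2^{(m-k)/2}$. The components of $x$, normalized in the same way, all equal
$x$. Hence
\[
 2^{k-m}\sum_\omega\|f_\omega-x\|^2\le\|f^m-x\|^2\le1/16 .
\]
So $\|f_\omega-x\|>1/2$ for at most a quarter of the indices, and the same
holds for $\|g_\omega-y\|$. For at least half of the indices, therefore,
Lemma~\ref{Lreach} gives $a_\omega\in\mathcal B(t_k)$ with
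$(a_\omega f_\omega,g_\omega)\ge\delta_k$. Put $a_\omega=0$ for the others. Take
$c=p(t_m)$, $p\in\mathcal P(t_m)$, as in \eqref{indep}. Then
\[
 |(cf^m,g^m)|\ge2^{k-m}\sum_\omega(a_\omega f_\omega,g_\omega)-2\eps_k
 \ge\delta_k/4 .
\]
On the other hand $\|\hat c\|\le1$, and $\|\hat c-p(T)\|\le1/m$ by
\eqref{cont}. Since $(p(T)f,g)=0$, we obtain
\[
 \delta_k/4\le|(\hat cf^m,g^m)|\le1/m+\|f-f^m\|+\|g-g^m\| .
\]
The right side tends to zero as $m\to\infty$, while $k$ is fixed. This is a
contradiction.
\end{proof}

\medskip
{\large\textbf{Proof of Theorem \ref{D}}}

\medskip
We shall find a nilpotent operator $N\in\mathcal T$ with corner $B$, near which
any small error in the corner can be removed by a similarity that is unitary
in $\KK$. First we need more elements of $\mathcal T$.

\begin{Lem}\label{Lclass}
Let $N'$ be an at most countable, possibly empty, orthogonal sum of cells
$C_d^\pm$ with $d\le4$. Then
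$(C_4^+\oplus C_4^-)^{(\infty)}\oplus N'\in\mathcal T$.
\end{Lem}

\begin{proof}
For a square matrix $a$ let $h(a)=a\oplus a^*$. This operator is self-adjoint
for the symmetry $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.
We have $h(a\oplus b)\cong h(a)\oplus h(b)$, and $h(XaX^{-1})\cong h(a)$ by
means of $X\oplus(X^*)^{-1}$. For the nilpotent Jordan block $a$ of size $d$ we
have $a^*=\phi a\phi$, where $\phi$ is the flip. So $h(a)$ is isomorphic to
$a\oplus a$ with the symmetry
$\left(\begin{smallmatrix}0&\phi\\\phi&0\end{smallmatrix}\right)$, that is, to
$C_d^+\oplus C_d^-$.

Every nilpotent matrix is a limit of nilpotent matrices with a single Jordan
block: replace the zeros on the superdiagonal of its Jordan form by a small
number. Applying this to a matrix with blocks of sizes $2,\dots,7$, we deduce
from Lemma~\ref{Llimit} that
\[
 \Omega=\bigoplus_{d=1}^7(C_d^+\oplus C_d^-)^{(\infty)}\in\mathcal T .
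\]

Now let $a$ be the $8\times8$ matrix with two chains
$x_1\mapsto\dots\mapsto x_4\mapsto0$ and $y_1\mapsto\dots\mapsto y_4\mapsto0$.
For $r=1,2,3$, modify it by sending $x_4$ to a small nonzero multiple of
$y_{5-r}$. The result has rank $6$ and nilpotency index $4+r$, so its blocks
have sizes $4+r$ and $4-r$. The operator $(C_4^+\oplus C_4^-)^{(\infty)}$ is
isomorphic to a sum of four copies of $h(a)^{(\infty)}$. Modify three of them,
using $r=1,2,3$. This shows that the operator in the statement is a norm limit
of operators isomorphic to $\Omega\oplus N'\cong\Omega$.
\end{proof}

For an operator $X:\KK_2\to\KK_1$ between Krein spaces with symmetries $J_2$
and $J_1$, put $X^\odd=\frac12(X-J_1XJ_2)$. Call $X$ \emph{odd} if $X=X^\odd$.
For a self-adjoint $N$,
\begin{equation}\label{oddpart}
 N^\odd=\tfrac12(N-N^*)=\begin{pmatrix}0&N_{12}\\-N_{12}^*&0\end{pmatrix}.
\end{equation}

\begin{defin}
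Self-adjoint operators $N_1$ in $\KK_1$ and $N_2$ in $\KK_2$ are
\emph{transversal} if the map
\[
 \Theta_{N_1,N_2}(X)=(N_1X-XN_2)^\odd
\]
takes the space of all operators $\KK_2\to\KK_1$ onto the space of odd ones. An
operator transversal to itself is called \emph{regular}.
\end{defin}

The relation is symmetric, since
$\Theta_{N_1,N_2}(X)^\#=-\Theta_{N_2,N_1}(X^\#)$, where $X^\#=J_2X^*J_1$. It is
stable under small perturbations, since surjections between Banach spaces form
an open set. Two finite orthogonal sums are transversal if and only if each
summand of one is transversal to each summand of the other.

\begin{Lem}\label{Lcorr}
Let $N$ be regular in $\KK$, and let $\eps>0$. There is $\eta>0$ with the
following property. If $T$ is self-adjoint in $\KK$, $\|T-N\|\le\eta$ and
$\|B-N_{12}\|\le\eta$, then some $A\cong T$ in $\KK$ satisfies $A_{12}=B$ and
$\|A-N\|<\eps$.
\end{Lem}

\begin{proof}
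We use Graves' theorem \cite{Gr} in the following form. Let $\Theta$ be a
bounded linear map of real Banach spaces under which every $Z$ has a preimage
of norm at most $\varkappa\|Z\|$. Let $\Psi$ be a $C^1$ map with
$\|\Psi'(X)-\Theta\|\le1/(2\varkappa)$ for $\|X\|\le r$. Then the equation
$\Psi(X)=Z$ has a solution with $\|X\|\le r$ whenever
$\|Z-\Psi(0)\|<r/(2\varkappa)$.

If $X^\#=-X$, then $e^X$ is unitary in $\KK$. So
$\Psi_T(X)=(e^{-X}Te^X)^\odd$ maps the real Banach space of such $X$ into that
of odd self-adjoint operators. The derivative $\Theta=\Psi_N'(0)$ is the
restriction of $\Theta_{N,N}$. It is onto, because $\Theta_{N,N}(X)=Z=Z^\#$
implies $\Theta_{N,N}(\frac12(X-X^\#))=Z$. Both $e^{-X}Te^X$ and $\Psi_T'(X)$
are continuous in $(X,T)$. Hence there is $r>0$ such that, for $\|X\|\le r$ and
$\|T-N\|\le r$, Graves' hypothesis holds and $\|e^{-X}Te^X-N\|<\eps$. Take
$\eta<\min\{r,r/(4\varkappa)\}$, solve
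$\Psi_T(X)=\left(\begin{smallmatrix}0&B\\-B^*&0\end{smallmatrix}\right)$, and
put $A=e^{-X}Te^X$.
\end{proof}

The operator $N$ will be assembled from five cells. Let
$(\alpha_+,\beta_+)=(\sqrt3,1)$ and $(\alpha_-,\beta_-)=(1,\sqrt3)$, and put
\[
 m_\pm=\begin{pmatrix}0&\alpha_\pm/\sqrt2&\beta_\pm\\0&0&\alpha_\pm/\sqrt2\\
 0&0&0\end{pmatrix},\qquad
 q_\pm=\begin{pmatrix}0&\alpha_\pm&0&\beta_\pm\\0&0&\beta_\pm&0\\
 0&0&0&\alpha_\pm\\0&0&0&0\end{pmatrix}.
\]
For $m_\pm$ and $q_\pm$ the symmetry is $\pm\phi$, where $\phi$ reverses the
order of the coordinates. These matrices are real and symmetric about the
antidiagonal, so they are cells. Inspection of $m_\pm^2$ and $q_\pm^3$ gives
$m_\pm\cong C_3^\pm$ and $q_\pm\cong C_4^\pm$.

Since $\alpha_\pm^2+\beta_\pm^2=4$, the matrix $\frac12(q_\pm-q_\pm^*)$ is
orthogonal, and $\frac12(m_\pm-m_\pm^*)$ has eigenvalues $0,i,-i$. By
\eqref{oddpart}, the corner of $q_\pm$ is a unitary map $\CC^2\to\CC^2$, that of
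$m_+$ is an isometry $\CC\to\CC^2$, and that of $m_-$ is a coisometry
$\CC^2\to\CC$. The fifth cell is
\[
 \nu=\begin{pmatrix}1&1\\-1&-1\end{pmatrix}\cong C_2^+,\qquad
 \text{with the symmetry }\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
For a Hilbert space operator $S=S^*$, the operator
$\nu\otimes S=\left(\begin{smallmatrix}S&S\\-S&-S\end{smallmatrix}\right)$ is
self-adjoint and has corner~$S$.

\begin{Lem}\label{Lblocks}
Let $N^0=m_+^{(k)}\oplus m_-^{(l)}\oplus q_+^{(\infty)}\oplus q_-^{(\infty)}$,
where $0\le k,l\le\infty$, and let $S=S^*$.
\begin{enumerate}
\item $N^0$ is regular and is transversal to $\nu\otimes S$.
\item If $S$ is positive and invertible, then $\nu\otimes S$ is regular and
$\nu\otimes S\cong\nu\otimes1$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Suppose that a cell $N_1$ and a self-adjoint matrix $N_2$ are not
transversal. Then some odd $Z\ne0$ is orthogonal to all $N_1X-XN_2$ in the
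trace inner product. This means that $N_1^*Z=ZN_2^*$. Multiplying by $J_1$ on
the left and by $J_2$ on the right, we also get $N_1Z=ZN_2$. So $ZZ^*$ commutes
with $N_1$. A normal matrix commuting with a single Jordan block is scalar, so
we may assume that $ZZ^*=1$. Hence $\dim\KK_2\ge\dim\KK_1$, and in the case of
equality $Z$ is a Hilbert space unitary intertwining $N_1$ and $N_2$. The case
$\KK_1=\KK_2$, $N_1=N_2$ is impossible, since $Z$ would then be a nonzero odd
scalar.

Now $\|m_+^2\|=3/2\ne1/2=\|m_-^2\|$ and $\|q_+^3\|=3\ne\sqrt3=\|q_-^3\|$.
Taking the larger matrix as $N_1$, we conclude that any two of $m_\pm,q_\pm$,
equal or not, are transversal, and that each of them is transversal to $s\nu$
for every real $s$. Passing to multiple copies replaces $\Theta$ by its tensor
product with an identity map, which is still onto. Hence $N^0$ is regular.

Let $N_1$ be one of $m_\pm,q_\pm$, and let $\Theta_s=\Theta_{N_1,s\nu}$. This
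surjection of finite-dimensional spaces has the right inverse
$R_s=\Theta_s^*(\Theta_s\Theta_s^*)^{-1}$. In fixed bases, $\Theta_s$ and $R_s$
are matrices of continuous functions of $s\in\mathbb R$. Replace each entry
$\psi(s)$ by the operation of right multiplication by $\psi(S)$. This
substitution is a unital homomorphism. It turns $\Theta_s$ into
$\Theta_{N_1\otimes1,\,\nu\otimes S}$, and $R_s$ into a right inverse of that
map. So $N^0$ is transversal to $\nu\otimes S$.

(2) For an odd $X$, the two off-diagonal entries of
$\Theta_{\nu\otimes S,\nu\otimes S}(X)$ are $SX_{12}+X_{12}S$ and
$-(SX_{21}+X_{21}S)$. They can be prescribed arbitrarily, because $SY+YS=Z$ is
solved by $Y=\int_0^\infty e^{-\tau S}Ze^{-\tau S}\,d\tau$. Finally, let
$u_0,u_1$ be a basis \eqref{can} for $\nu$. The map
\[
 u_0\otimes x+u_1\otimes y\ \mapsto\ u_0\otimes S^{-1/2}x+u_1\otimes S^{1/2}y
\]
preserves the form and transforms $\nu\otimes1$ into $\nu\otimes S$.
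\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $B=V|B|$ be the polar decomposition. For a Borel set $\Delta$, let
$H_-(\Delta)$ and $H_+(\Delta)$ be the spectral subspaces of $|B|$ and $|B^*|$.
As $B$ is not compact, after multiplying it by a positive number we may assume
that $1$ lies in the essential spectrum of $|B|$. The quantities
\[
 k=\dim H_+([0,\eta]),\qquad l=\dim H_-([0,\eta])
\]
are nondecreasing in $\eta$ and take values in $\{0,1,\dots,\infty\}$. So they
are constant for all small $\eta>0$. Form the operator $N^0$ of
Lemma~\ref{Lblocks} with these constant values. Its corner is a partial
isometry of infinite rank, with kernel of dimension $l$ and cokernel of
dimension $k$.

By Lemma~\ref{Lblocks}(1) there is $\eps>0$ such that every self-adjoint $N^1$
with $\|N^1-N^0\|<\eps$ is regular and is transversal to $\nu\otimes|B|$. Take
$\eta$ from Lemma~\ref{Lcorr} for $N^0$ and $\eps$. Decrease it so that
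$\eta<1/2$ and the two dimensions above equal $k$ and $l$. Put
\[
 I=[1-\eta,1+\eta],\qquad H'_\pm=H_\pm([0,\eta]\cup I),\qquad
 H''_\pm=H_\pm\ominus H'_\pm .
\]
Then $B=B'\oplus B''$, where $B':H'_-\to H'_+$ and $B'':H''_-\to H''_+$.

The operator $B'$ is within $\eta$ of the partial isometry $H'_-\to H'_+$ which
equals $V$ on $H_-(I)$ and zero on $H_-([0,\eta])$. This partial isometry has
the same rank, kernel dimension and cokernel dimension as $N^0_{12}$. So we can
identify $H'_\pm$ unitarily with the two components of the space of $N^0$ in
such a way that $\|B'-N^0_{12}\|\le\eta$. Lemma~\ref{Lcorr} with $T=N^0$ gives
\[
 N^1\cong N^0,\qquad N^1_{12}=B',\qquad\|N^1-N^0\|<\eps .
\]
Next identify $H''_+$ with $H''_-$ by means of $V$. Then $B''$ becomes the
restriction $S\ge\eta$ of $|B|$ to $H''_-$. Put
\[
 N=N^1\oplus(\nu\otimes S),
\]
omitting the second summand if $H''_-=\{0\}$. This is a self-adjoint operator
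in $\KK$ with $N_{12}=B$.

The operator $N$ is regular. Indeed, both summands are regular, and they are
transversal because $\nu\otimes S$ is an orthogonal summand of $\nu\otimes|B|$.
Moreover $N\cong N^0\oplus(\nu\otimes1)$, so $N\in\mathcal T$ by
Lemma~\ref{Lclass}. Hence there are quasinilpotent transitive self-adjoint
operators $T$ arbitrarily close to $N$. For such a $T$, close enough,
Lemma~\ref{Lcorr} applied to $N$ gives $A\cong T$ with $A_{12}=B$. The operator
$A$ is self-adjoint in $\KK$, so it has the stated matrix form. Being similar
to $T$, it is quasinilpotent and transitive.
\end{proof}

\end{document}
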